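# Mass gap and uniqueness for affine Toda field theories, up to and including the critical coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the sinh-Gordon model, the Bullough–Dodd model and all real-coupling affine Toda field theories on the plane, with no bare mass. The construction covers the whole range of Gaussian multiplicative chaos, including the critical value. We prove that the Gibbs measure is unique, satisfies the Osterwalder–Schrader axioms and has a mass gap. A construction with a mass gap was previously known for sinh-Gordon with $b^2<1/2$. Our proof cuts the plane along circles and estimates the field inside each disc uniformly in its boundary value. It uses no correlation inequalities.

## 1. Introduction

Fix $\alpha_1,\dots,\alpha_n\in\mathbb R^r$ and $\mu_1,\dots,\mu_n>0$. We study the $\mathbb R^r$-valued field with formal law

$$\exp\Big(-\int_{\mathbb R^2}\Big[\frac1{4\pi}|\nabla\phi|^2+\sum_i\mu_i :\!e^{\alpha_i\cdot\phi}\!:\Big]dx\Big)D\phi .$$

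Our only assumption is:

**(H)** $0<\gamma_i:=|\alpha_i|\le2$ for all $i$, and $0$ is an interior point of the convex hull of the $\alpha_i$.

The second condition says that $\max_i\alpha_i\cdot u\ge c|u|$ for all $u\in\mathbb R^r$. The main examples are:

- the sinh-Gordon model, $\alpha=(2b,-2b)$ with $0<b\le1$;
- the Bullough–Dodd model, $\alpha=(2b,-b)$ with $0<b\le 1$;
- the affine Toda theories [AFZ, BCDS], where the $\alpha_i$ are a common multiple of the simple roots of an affine Dynkin diagram.

### Previous results

With an added bare mass, exponential interactions go back to Albeverio and Høegh-Krohn [AHK]; see also [BDV]. Without it, the difficulty is that renormalisation destroys the uniform convexity of the potential.

For massless sinh-Gordon with $b<1$, Guillarmou, Gunaratnam and Vargas [GGV] constructed the model on a cylinder. Barashkov, Oikarinen and Wong [BOW] bounded its free energy and noted that their bounds also hold for Bullough–Dodd. Abdelghani, Bauerschmidt, Hofstetter and Zeitouni [ABHZ] proved a mass gap for the hierarchical model.

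The best result on the plane is due to Abdelghani, Bauerschmidt, Bodineau and Dagallier [ABBD]. For sinh-Gordon with $b^2<1/2$, they prove a uniform log-Sobolev inequality. They deduce that the zero-boundary infinite-volume limit exists, satisfies the Osterwalder–Schrader axioms and has a mass gap. They expect their method to extend to $b^2<1$. It relies on correlation inequalities for one-component fields with an even potential.

### Result

For a disc $D$ and an admissible harmonic function $h$, let $\nu_{D,h}$ be the model in $D$ with boundary value $h$. These measures and Gibbs measures are defined in Section 2. Write $B_\rho=B(0,\rho)$, and let $\|\cdot\|_\rho$ be the total variation distance between laws of $\phi|_{B_\rho}$. A *cylinder function* is $\tilde F(\phi(f_1),\dots,\phi(f_k))$ with $\tilde F\in C_b^\infty$ and $f_j\in C_c^\infty$.

**Theorem.** Assume (H). There are a probability measure $\nu_\infty$ on $\mathcal S'(\mathbb R^2;\mathbb R^r)$ and constants $m,\lambda>0$ with the following properties.

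**(a) Uniqueness.** For every $\rho$,
$$\lim_{R\to\infty}\ \sup_h\|\nu_{B_R,h}-\nu_\infty\|_\rho=0 .$$
The measure $\nu_\infty$ is the unique Gibbs measure on $\mathcal D'(\mathbb R^2;\mathbb R^r)$.

**(b) Exponential mixing.** Let $\nu$ be $\nu_\infty$ or any $\nu_{D,h}$. If $F,G\in L^2(\nu)$ depend on the field in two open sets at distance $t$, then
$$|\operatorname{Cov}_\nu(F,G)|\le 2e^{-mt}\sqrt{\operatorname{Var}_\nu F\,\operatorname{Var}_\nu G}.$$
For cylinder functions, $\operatorname{Var}_\nu F\le\lambda^{-1}\nu(\|\delta F/\delta\phi\|_{L^2}^2)$.

**(c) Axioms and mass gap.** The measure $\nu_\infty$ is not Gaussian, and its moments satisfy the Osterwalder–Schrader axioms. The Hamiltonian $H$ has a unique vacuum, and $m_{\rm phys}:=\inf(\operatorname{spec}H\setminus\{0\})$ lies in $[m,\infty)$.

**(d) Mass–coupling relation.** If $n=r+1$ and $\sum_i n_i\alpha_i=0$ with $n_i>0$, then
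$$m_{\rm phys}=C(\alpha)\Big(\prod_i\mu_i^{n_i}\Big)^{1/\sum_i n_i(2+\gamma_i^2/2)},\qquad 0<C(\alpha)<\infty .$$

To my knowledge, the following parts are new.

1. The construction on the plane and the mass gap for Bullough–Dodd and for higher-rank affine Toda theories, at any coupling.
2. The same for sinh-Gordon with $1/2\le b^2\le1$. The self-dual point $b=1$ is raised as an open problem in [BOW], which reports the speculation that it is massless. We show that the theory defined by critical chaos is massive.
3. Uniqueness of the Gibbs measure, with no growth condition at infinity, even for sinh-Gordon with $b^2<1/2$.

We do not prove a log-Sobolev inequality or compute $C(\alpha)$.

### Method

We start from the cutting principle of Kandel, Mnev and Wernli [KMW]. Cut along a circle, and write the field inside as a Dirichlet field plus the harmonic extension of its boundary value. The interaction is compatible with the cut provided the tadpole is renormalised locally, rather than set to zero in each piece. Non-perturbative versions of this principle appear in [GRS, GKRV].

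We show that the field inside a disc is a free field plus an $H^1$ function, with an interior bound independent of the boundary value (Section 5). So, whatever happens outside, the Hessian of the action is coercive on the central unit square with probability at least $3/4$. The Dirichlet Poincaré inequality on the disc turns this random local coercivity into a global gap (Section 6). Uniqueness follows from the recurrence of the plane and the Dirichlet-to-Neumann energy on the cut (Section 7).

Several ideas are borrowed.

- The uniform bound is an analogue of the Keller–Osserman bound and of "coming down from infinity" [MW].
- The synchronous coupling is used as in [FS].
- Combining the Helffer–Sjöstrand formula [HS] with conditional Poincaré inequalities goes back to [He, Le]. The exponential weights are those of Agmon and Combes–Thomas. A related dynamical strategy is in [DG].
- Lemma 3.3 uses the barrier method of [DRSV]. Related capacity estimates are in [RV].

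## 2. Setting

Constants may depend on $\alpha$ and $\mu$. Squares are closed and axis-parallel, and $Q_0=[-\frac12,\frac12]^2$. We write $\|\cdot\|_Q$ for the $L^2(Q)$ norm and $\bar u_Q$ for the mean of $u$ on $Q$. We use the Brascamp–Lieb inequality, the Bakry–Émery estimates and Gaussian isoperimetry, all in finite dimension [BGL].

### 2.1 The interaction

Put $\langle f,g\rangle_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$. For a disc $D$, let $X_D$ be the Gaussian free field with Cameron–Martin space $(H^1_0(D;\mathbb R^r),\langle\cdot,\cdot\rangle_\nabla)$. Let $\phi_\varepsilon$ denote circle averages. Set
$$M_i(\phi)=\lim_{\varepsilon\to0}c_i(\varepsilon)\,\varepsilon^{\gamma_i^2/2}e^{\alpha_i\cdot\phi_\varepsilon(x)}dx,\qquad W(\phi)=\sum_i\mu_iM_i(\phi),$$
where $c_i(\varepsilon)=1$ if $\gamma_i<2$ and $c_i(\varepsilon)=\sqrt{\log(1/\varepsilon)}$ if $\gamma_i=2$.

We quote one result about these measures. *For $\phi=X_D$, the limit exists in probability in the vague topology on $D$. It has no atoms, and the mass of any compact subset of $D$ has a finite moment of order $1/2$.* See [BP] for $\gamma_i<2$, and [DRSV, HRV, JS, Po] for $\gamma_i=2$.

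Fix a sequence $\varepsilon_k\to0$ along which the convergence is almost sure for every $X_{B_j}$, $j\in\mathbb N$, and define $M_i$ along it. Then $M_i(\phi)$ is a local function of $\phi$. Whenever it is defined,
$$M_i(\phi+f)=e^{\alpha_i\cdot f}M_i(\phi)\quad\text{for all continuous }f.\tag{2.1}$$

The counterterm does not depend on the domain. For $\gamma_i<2$, $M_i(X_D)$ is the Wick exponential times $e^{\gamma_i^2\tau_D/2}$, where $\tau_D$ is the logarithm of the conformal radius. This is the point-splitting tadpole of [KMW, §5].

A harmonic function $h:D\to\mathbb R^r$ is *admissible* if $W(h+X_D)(D)<\infty$ almost surely. Bounded $h$ are admissible, by Lemma 3.1 and scaling. For admissible $h$, define
$$\nu_{D,h}(F)=Z^{-1}\,\mathbb E\big[F(h+X_D)e^{-W(h+X_D)(D)}\big].$$
Under this measure $W(\phi)(D)$ has all moments.

### 2.2 Cutting

For a disc $B$, fix an orthonormal basis $f_k\in C_c^\infty(B;\mathbb R^r)$ of $H^1_0(B;\mathbb R^r)$. When the series converges as a distribution, put
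$$\phi^B=\phi-\sum_k\langle\phi,f_k\rangle_\nabla f_k,\qquad h_B(\phi)=\phi^B|_B .$$
A law on $\mathcal D'(U;\mathbb R^r)$ is *Gibbs* if the following holds for every disc $B\Subset U$: almost surely $h_B(\phi)$ is defined and admissible, and the conditional law of $\phi|_B$ given $\phi^B$ is $\nu_{B,h_B(\phi)}$.

Each $\nu_{D,h}$ is Gibbs in $D$. Indeed, for $\phi=h+X_D$, the Markov property says that the series is a copy of $X_B$ independent of $\phi^B$, and that $h_B(\phi)$ is harmonic. The circle $\partial B$ has no mass by Lemma 3.1. By locality, $W(\phi)(D\setminus\bar B)$ is a function of $\phi^B$.

### 2.3 Finite-dimensional slices

Let $\delta=2^{-N}$, and triangulate the plane by cutting the squares of $\delta\mathbb Z^2$ along parallel diagonals. Let $e_x$ be the piecewise affine hat function at the node $x$. Write $[u]=\sum_xu(x)e_x$ for the interpolant of $u$.

Let $E_N(D)$ be the space of functions $V=\sum V_xe_x$, where $V_x\in\mathbb R^r$ and the sum runs over nodes with $\operatorname{supp}e_x\subset D$. These spaces increase with $N$, and their union is dense in $H^1_0(D)$. Put
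$$|V|_N^2=\delta^2\sum_x|V_x|^2,\qquad\text{so that}\qquad\|V\|_{L^2}\le|V|_N\le C\|V\|_{L^2}.$$
A similar equivalence holds on each triangle. Also $2\pi\langle V,V'\rangle_\nabla=\sum_{xy}(V_x-V_y)\cdot(V'_x-V'_y)$, summed over horizontal and vertical edges.

Write $X_D=\xi+Y$, where $\xi$ is the $\langle\cdot,\cdot\rangle_\nabla$-orthogonal projection onto $E_N(D)$. Under $\nu=\nu_{D,h}$, with $\phi=h+\xi+Y$, the conditional law $\nu^Y$ of $\xi$ given $Y$ is proportional to $e^{-S(\xi)}d\xi$, where
$$S(\xi)=\tfrac12\|\xi\|_\nabla^2+\sum_i\mu_i\int_De^{\alpha_i\cdot\xi}\,dM_i(h+Y).$$
The function $S$ is smooth, and
$$\operatorname{Hess}S(V,V)=\|V\|_\nabla^2+\sum_i\mu_i\int_D(\alpha_i\cdot V)^2dM_i(\phi).\tag{2.2}$$

For a disc $B\Subset D$, let $\mathcal T_N^B$ be generated by $Y$ and the component of $\xi$ orthogonal to $E_N(B)$. By Kolmogorov's zero–one law, up to null sets, $\sigma(Y)$ decreases to the trivial $\sigma$-algebra and $\mathcal T_N^B$ decreases to $\sigma(\phi^B)$. Since $\nu$ is equivalent to the Gaussian law, reverse martingale convergence gives
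$$\nu^Y(F)\to\nu(F),\qquad\nu(F\mid\mathcal T^B_N)\to\nu(F\mid\phi^B)\tag{2.3}$$
almost surely and in $L^p(\nu)$, for $F\in L^p(\nu)$ and $1\le p<\infty$.

**Lemma 2.1.** If $0\le f\le1$ and $\Sigma=\int f\,dW(\phi)$, then $\operatorname{Var}_\nu\Sigma\le\nu(\Sigma)$.

*Proof.* By Cauchy–Schwarz and (2.2), $(\partial_V\Sigma)^2\le\Sigma\cdot\operatorname{Hess}S(V,V)$. The Brascamp–Lieb inequality gives $\operatorname{Var}_{\nu^Y}\Sigma\le\nu^Y(\Sigma)$. Average over $Y$ and use (2.3). ∎

## 3. Estimates for the free field

### 3.1 Whitney squares

For $a\ge2$, let $\zeta=\zeta_a=(1-|x|^2/a^2)_+$. This function is 1-Lipschitz. For $\eta\le1/10$, tile $B_a$ by the maximal dyadic squares $Q$ with side $\ell_Q\le\eta\inf_Q\zeta$. Then
$$\ell_Q\le\eta\zeta\le3\ell_Q\quad\text{on }Q,$$
and there are $O_{a,\eta}(1/\ell)$ squares of side $\ell$.

Suppose that $|\bar w_Q|\le L\|\nabla w\|_Q+y_Q$ for every $Q$. Summing the Poincaré inequalities $\|w\|_Q^2\le\ell_Q^2(|\bar w_Q|^2+\|\nabla w\|_Q^2)$ gives
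$$\int\zeta^2|w|^2\le9(1+2L^2)\eta^2\int\zeta^4|\nabla w|^2+18\eta^{-2}\sum_Q\ell_Q^4y_Q^2.\tag{3.1}$$

### 3.2 Small squares

Let $Q$ have centre $z$ and side $\ell\le1$, with $B^*=B(z,2\ell)\subset D$. On $B^*$ write $X_D=X_{B^*}+\mathfrak h$, with $\mathfrak h$ harmonic and independent of $X_{B^*}$.

Let $e$ be a unit vector. The explicit Green functions of discs show that on $Q$ the field $e\cdot\mathfrak h$ has variance at most $\log(1/\ell)+C_D$, and its increments have variance at most $C|x-y|^2/\ell^2$. Dudley's bound and Gaussian concentration give
$$\mathbb E\,e^{p\sup_Qe\cdot\mathfrak h}\le C_D\ell^{-p^2/2}\quad(0\le p\le1),\qquad\mathbb E\sup_Q|\mathfrak h|^2\le C_D\log(2/\ell).\tag{3.2}$$
By scaling, $M_i(X_{B^*})$ pulled back to $B_2$ has the law of $\ell^{2+\gamma_i^2/2}M_i(X_{B_2})$.

**Lemma 3.1.** Let $\beta=\min_i\gamma_i^2/16$. If $a\ge2$ and $B_a\subset D$, then $\int_{B_a}\zeta_a^{-2\beta}dW(X_D)<\infty$ almost surely. A fixed line or circle almost surely has no $W(X_D)$-mass.

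*Proof.* Scaling and (3.2) with $p=\gamma_i/2$ give
$$\mathbb E\big[M_i(X_D)(Q)^{1/2}\big]\le C\ell^{1+\gamma_i^2/8}\le C\ell^{1+2\beta}.$$
Sum over Whitney squares, using subadditivity of the square root. The half moment of the integral is at most $C\sum_k2^k2^{k\beta}2^{-k(1+2\beta)}<\infty$. For the second claim, cover a compact piece of the curve by $O(1/\ell)$ squares and let $\ell\to0$. ∎

### 3.3 Thickness

Let $Q$ be a unit square and $K\ge1$. A measure $M$ is *$K$-thick on $Q$* if there is a probability measure $\sigma\le KM$ on $Q$ such that
$$\Big|\int u\,d\sigma-\bar u_Q\Big|\le K\|\nabla u\|_Q\quad\text{for all Lipschitz }u.\tag{3.3}$$
This condition on $M$ is vaguely closed, hence measurable.

**Lemma 3.2.** Suppose $M$ is $K$-thick on $Q$, and $u$ is Lipschitz with $\|u\|_{H^1(Q)}\le L$. Then $e^uM$ is $K'$-thick on $Q$, with $K'$ depending only on $K$ and $L$.

*Proof.* Applying (3.3) to $|u|$ gives $\int|u|\,d\sigma\le(K+1)L$. Let $\sigma'$ be $\sigma$ conditioned on $\{|u|\le2(K+1)L\}$. Then $\sigma'\le2\sigma$ and $\sigma'\le2Ke^{2(K+1)L}e^uM$. Applying (3.3) to $|f-\bar f_Q|$ gives $\int|f-\bar f_Q|\,d\sigma'\le2(K+1)\|\nabla f\|_Q$. ∎

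**Lemma 3.3.** Let $D\supset B_2$. Almost surely, each $M_i(X_D)$ is $K$-thick on $Q_0$ for some finite $K$.

*Proof.* By (2.1), this event is unchanged when an element of $E_N(D)$ is added to the field. By the zero–one law, it suffices to show that it has positive probability.

Consider a nonzero measure $\sigma$ on $Q_0$ with
$$I(\sigma):=\iint\log\frac2{|x-y|}\,d\sigma\,d\sigma<\infty .$$
It belongs to $H^{-1}(\mathbb R^2)$. By Sobolev extension and the Poincaré inequality, its normalisation satisfies (3.3) for some $K$. So it suffices to find, with positive probability, such a measure below a multiple of $M_i$.

*Truncation.* Put $\gamma=\gamma_i$, $X=\alpha_i\cdot X_D/\gamma$ and $Q'=[-\frac18,\frac18]^2$. For $x\in Q'$, the process $\mathsf B_t(x)=X_{e^{-t}}(x)-X_1(x)$ is a standard Brownian motion. For a constant $\kappa\ge1$, set
$$R_t=\kappa+2t-\mathsf B_t,\qquad g_t=\begin{cases}e^{\gamma\mathsf B_t-\gamma^2t/2},&\gamma<2,\\ (R_t)_+\,e^{2\mathsf B_t-2t},&\gamma=2.\end{cases}$$
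Let $G_t(x)$ be the event that $R_s(x)>3\log(1+s)$ for all $s\le t$. If $\gamma=2$, require also that $R_t(x)\le A\sqrt t$. For $t\ge1$, let $\sigma_t$ be the measure on $Q'$ with density $\sigma_t(x)=g_t(x)1_{G_t(x)}$.

*First moment.* If $\gamma<2$, Girsanov's theorem shows that $\mathbb E\sigma_t(x)$ is the probability of $G_t$ when $R$ is a Brownian motion from $\kappa$ with drift $2-\gamma>0$. If $\gamma=2$, it is $\kappa$ times the probability of $G_t$ when $R$ is a three-dimensional Bessel process from $\kappa$. In both cases $R_s/\log s\to\infty$ almost surely. So for large fixed $\kappa$ and $A$, we have $\frac12\le\mathbb E\sigma_t(x)\le\kappa$ for all $t\ge1$.

*Second moment.* On the event $R_s>3\log(1+s)$,
$$g_s\le\Gamma(s):=Ce^{2s}(1+s)^{-3}.$$
For $\gamma<2$ this holds because $2\gamma-\gamma^2/2<2$. For $\gamma=2$ it holds because $g_s=R_se^{2\kappa+2s-2R_s}$.

Let $e^{-u}=|x-y|/2$. If $t\le u$, then $\mathbb E\sigma_t(x)\sigma_t(y)\le\kappa\Gamma(t)\le C\Gamma(u)$. If $t>u$, put $u'=u-\log3>0$ and keep only these constraints:

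- $R(x)>0$ on $[0,u']\cup[u,t]$;
- $R_u(y)>3\log(1+u)$, and $R(y)>0$ on $[u,t]$.

Condition on the field outside the disjoint discs of radius $e^{-u}$ about $x$ and $y$. This determines $R_s(x)$ for $s\le u'$, as well as $R_u(x)$ and $R_u(y)$. The increments of $\mathsf B(x)$ and $\mathsf B(y)$ after time $u$ are conditionally independent Brownian motions. The process $g$, killed when $R$ hits $0$, is a supermartingale. Hence
$$\mathbb E\sigma_t(x)\sigma_t(y)\le\Gamma(u)\,\mathbb E\big[g_u(x);\,R(x)>0\text{ on }[0,u']\big]\le\big(\kappa+\sqrt{\log3}\big)\Gamma(u),$$
by Girsanov's theorem and optional stopping. In all cases,
$$\mathbb E\sigma_t(x)\sigma_t(y)\le C|x-y|^{-2}\log^{-3}(2/|x-y|).$$
Therefore $\sup_t\mathbb E I(\sigma_t)<\infty$ and $\sup_t\mathbb E\sigma_t(Q')^2<\infty$.

*Limit.* By the Paley–Zygmund and Markov inequalities, the event $\{\sigma_t(Q')\ge c,\ I(\sigma_t)\le C\}$ has probability bounded below, for suitable $c,C$. With positive probability it occurs for infinitely many $t=\log(1/\varepsilon_k)$. A weak limit point $\sigma$ along these times is nonzero, and $I(\sigma)\le C$ by lower semicontinuity. By the definition of $M_i$, we have $\sigma\le Ae^{-\gamma X_1}M_i$. The function $X_1$ is bounded on $Q'$, which completes the proof. ∎

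**Lemma 3.4.** There is a deterministic $K$ with the following property. For $Q$ and $D$ as in §3.2, there is a function $\Xi_Q\ge0$ of $X_D$ with $\mathbb E\,\Xi_Q^2\le C_D\log^2(2/\ell)$, such that for all $i$ and all Lipschitz $u$,
$$\bar u_Q\le K\|\nabla u\|_Q+\log\int_Qe^u\,dM_i(X_D)+\Xi_Q.\tag{3.4}$$

*Proof.* Let $\Xi_Q\in[0,\infty]$ be the smallest value for which (3.4) holds. It is measurable, since countably many $u$ suffice.

First take $D=B_2$ and $Q=Q_0$. By Lemma 3.3, choose $K$ so that the event $T$ that all the $M_i$ are $K$-thick has probability at least $3/4$. On $T$, Jensen's inequality for $\sigma$ gives $\Xi\le\log K$. By (2.1),
$$\Xi(X+f)\le\Xi(X)+C\|f\|_\nabla\qquad\text{for }f\in E_N(B_2).$$
On the event $\mathbb P(T\mid Y)\ge1/2$, Gaussian isoperimetry in the variable $\xi$ gives $\mathbb P(\Xi>\log K+Ct\mid Y)\le e^{-t^2/2}$. The probability of this event tends to 1 as $N\to\infty$. So $\Xi$ has Gaussian tails.

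In general, $\bar u_Q$ and $\|\nabla u\|_Q$ are scale invariant. Hence $\Xi_Q\le\Xi'+4\log(1/\ell)+2\sup_Q|\mathfrak h|$, where $\Xi'$ has the law just considered. Apply (3.2). ∎

## 4. A comparison inequality

Let $\nu=\nu_{D,h}$. We compare it with a measure $\nu'$ of one of two types:

- the *free case*: $\nu'$ is the law of $X_D$, and we set $h'=0$ and $\mu_i'=0$;
- the *interacting case*: $\nu'=\nu_{D,h'}$, and we set $\mu_i'=\mu_i$.

**Lemma 4.1.** For all large $N$ there is a random pair $(\phi,\phi')$ with the following properties.

1. The laws of $\phi$ and $\phi'$ are at most $3\nu$ and $3\nu'$. They converge to $\nu$ and $\nu'$ in total variation as $N\to\infty$.
2. The difference $w=\phi-\phi'$ is locally Lipschitz in $D$, and $\mathbb E\|w\|^2_{H^1(B)}<\infty$ for $B\Subset D$.
3. For every fixed $\chi\in C_c^{1,1}(D)$, as $N\to\infty$,
$$c_0\,\mathbb E\!\int\chi^2|\nabla w|^2+\mathbb E\sum_i\int\chi^2(\alpha_i\cdot w)\big(\mu_ie^{\alpha_i\cdot w}-\mu_i'\big)dM_i(\phi')\le C_0\,\mathbb E\!\int|\nabla\chi|^2|w|^2+o(1).\tag{4.1}$$

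The constants $c_0,C_0>0$ are absolute.

*Proof.* In this proof, constants in $O(\cdot)$ may depend on $D,h,h',\chi$, but not on $N$.

*The coupling.* Let $Z_N=\mathbb E[e^{-W(h+X_D)(D)}\mid Y]$, and define $Z_N'$ likewise from $h'$ and $\mu'$. Then $Z_N\to Z$ and $Z_N'\to Z'$ almost surely. So the event $\Omega_N=\{Z_N\ge Z/2,\ Z_N'\ge Z'/2\}$ has probability tending to 1.

Sample $Y$ from its Gaussian law conditioned on $\Omega_N$. Given $Y$, sample $\xi_0\sim\nu^Y$ and $\xi_0'\sim\nu'^Y$ independently. In the Euclidean space $(E_N(D),|\cdot|_N)$, solve
$$d\xi_t=-\nabla S(\xi_t)\,dt+\sqrt2\,d\mathsf B_t,\qquad d\xi'_t=-\nabla S'(\xi'_t)\,dt+\sqrt2\,d\mathsf B_t$$
with the same Brownian motion. The drifts are smooth and monotone, so the solutions are global. Each of the two processes is stationary.

Let $(\xi,\xi')$ be their value at an independent uniform time in $[0,1/\delta]$. Put $\phi=h+Y+\xi$ and $\phi'=h'+Y+\xi'$. The law of $\phi$ has density $1_{\Omega_N}Z/(\mathbb P(\Omega_N)Z_N)$ with respect to $\nu$, and likewise for $\phi'$. This proves 1.

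Write $w=g+v$, with $g=h-h'$ and $v=\xi-\xi'$. Under the Gaussian law, $\xi$ is a discrete free field with $O(\delta^{-2})$ nodes and variances $O(\log(1/\delta))$. By 1, the variable $L=1+\|v\|_\infty$ satisfies $\mathbb EL^2=O(\log^2(1/\delta))$. The same bound holds at time $0$. This proves 2.

*The energy balance.* The noise cancels in $v_t$, so
$$\frac d{dt}\,\frac12\big|[\chi v_t]\big|_N^2=-\partial_{[\chi^2v_t]}S(\xi_t)+\partial_{[\chi^2v_t]}S'(\xi_t').$$
Average this over $[0,1/\delta]$ and take expectations. For the deterministic vector $k=[\chi^2g]$, integration by parts gives $\mathbb E\,\partial_kS(\xi)=\mathbb E\,\partial_kS'(\xi')=0$. With $z=[\chi^2w]$, we obtain
$$\mathbb E\Big[\langle v,z\rangle_\nabla+\sum_i\int(\alpha_i\cdot z)\big(\mu_i\,dM_i(\phi)-\mu_i'\,dM_i(\phi')\big)\Big]\le O(\delta\log^2(1/\delta)).\tag{4.2}$$

*The interaction term.* We have $\|z-\chi^2w\|_\infty=O(\delta L)$. By 1, the total masses of $\mu_iM_i(\phi)$ and $\mu_i'M_i(\phi')$ are bounded in $L^2$. So replacing $z$ by $\chi^2w$ in the sum costs $o(1)$. By (2.1), the result is the second term of (4.1).

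*The gradient term.* Since $g$ is harmonic, $\sum_{y\sim x}(g_x-g_y)=O(\delta^4)$ near the support of $\chi$. Thus $\langle v,z\rangle_\nabla=\langle[w],z\rangle_\nabla+O(\delta^2L)$.

For an edge $xy$, put $s=\chi_x^2+\chi_y^2$. Then
$$\begin{aligned}(w_x-w_y)\cdot(\chi_x^2w_x-\chi_y^2w_y)&=\tfrac s2|w_x-w_y|^2+\tfrac12(\chi_x^2-\chi_y^2)(w_x-w_y)\cdot(w_x+w_y)\\&\ge\tfrac s4|w_x-w_y|^2-(\chi_x-\chi_y)^2(|w_x|^2+|w_y|^2).\end{aligned}$$
On a triangle having $xy$ as a leg, let $\Lambda=\sup|\nabla\chi|^2$. On that triangle,
$$\chi^2\le2s+C\delta^2\Lambda,\qquad(\chi_x-\chi_y)^2\le\delta^2\Lambda,\qquad\Lambda\le2|\nabla\chi|^2+O(\delta^2).$$
Summing over triangles gives, with absolute constants $c$ and $C$,
$$\langle[w],z\rangle_\nabla\ge c\int\chi^2|\nabla[w]|^2-C\int|\nabla\chi|^2|[w]|^2-O(\delta^2L^2).$$
Finally, $[w]-w=[g]-g$ is $O(\delta)$ in $W^{1,\infty}$ near the support of $\chi$. Inserting these bounds in (4.2) proves (4.1). ∎

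We always let $N\to\infty$ with the boundary values fixed. So the dependence of the $o(1)$ term on $h$ and $h'$ is harmless.

## 5. A bound independent of the boundary value

**Proposition 5.1.** Let $\rho\ge1$ and $D=B_{\rho+2}$. There is $C_\rho$ such that, for every admissible $h$, the coupling of Lemma 4.1 in the free case satisfies
$$\limsup_{N\to\infty}\mathbb E\|w\|^2_{H^1(B_\rho)}\le C_\rho .$$

*Proof.* All constants below are independent of $h$. Put $\zeta=\zeta_{\rho+1}$ and $\chi=\zeta^2$, so that $|\nabla\chi|\le2\zeta$. Let
$$\Sigma=\int\chi^2dW(\phi),\qquad\Sigma'=\int\chi^2dW(\phi'),\qquad A=\nu\Big(\int\chi^2dW\Big)<\infty.$$
Here $W=\sum\mu_iM_i$ throughout.

*Lower bound on the interaction term.* By Lemmas 4.1 and 2.1, $\mathbb E\Sigma\to A$ and $\mathbb E\Sigma^2\le3(A^2+A)$. The law of $\phi'$ is at most three times that of $X_D$, so $\mathbb E\log_+^2\Sigma'\le C$.

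By Jensen's inequality for $t\log t$, the second term of (4.1) is at least $\mathbb E[\Sigma\log(\Sigma/\Sigma')]$. By Jensen's inequality again and Cauchy–Schwarz, this is at least
$$A\log A-C(1+A)-o(1).\tag{5.1}$$

*Upper bound on the right side.* Let $Q$ be a Whitney square of $B_{\rho+1}$. Since $\zeta\ge\ell_Q$ on $Q$,
$$\int_Qe^{\alpha_i\cdot w}dM_i(\phi')=M_i(\phi)(Q)\le\mu_i^{-1}\ell_Q^{-4}\Sigma.$$
Apply (3.4) to the field $\phi'$ with $u=\alpha_i\cdot w$. Take the maximum over $i$ and use (H). This gives
$$|\bar w_Q|\le L\|\nabla w\|_Q+y_Q,\qquad y_Q=C\big(\log_+\Sigma+\log(2/\ell_Q)+\Xi_Q(\phi')\big),$$
with $L$ deterministic and independent of $\eta$. Since $\log_+^2\Sigma\le\Sigma$, we have $\mathbb Ey_Q^2\le C(A+\log^2(2/\ell_Q))$. Choosing $\eta$ small in (3.1) gives
$$4C_0\,\mathbb E\int\zeta^2|w|^2\le\frac{c_0}2\,\mathbb E\int\chi^2|\nabla w|^2+C(1+A).\tag{5.2}$$

*Conclusion.* Combining (4.1), (5.1) and (5.2),
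$$\frac{c_0}2\limsup_N\mathbb E\int\chi^2|\nabla w|^2+A\log A\le C(1+A).$$
This bounds $A$, and then the gradient term. Then (5.2) bounds $\limsup_N\mathbb E\int\zeta^2|w|^2$. The function $\zeta$ is bounded below on $B_\rho$, and the claim follows. ∎

**Corollary 5.2.** The following hold uniformly over admissible $h$, for $\nu=\nu_{B_3,h}$.

1. For every $\theta<1$ there is $K$ such that, with probability at least $\theta$, all the $M_i(\phi)$ are $K$-thick on $Q_0$.
2. For $f\in C_c^\infty(B_1;\mathbb R^r)$ and $p\ge2$, we have $\|\phi(f)\|_{L^p(\nu)}\le C\sqrt p\,\|f\|_{H^{-1}(\mathbb R^2)}$.

*Proof.* Use Proposition 5.1 with $\rho=1$. Since $M_i(\phi)=e^{\alpha_i\cdot w}M_i(\phi')$, statement 1 follows from Lemmas 3.2 and 3.3 and Markov's inequality.

Writing $\phi(f)=\phi'(f)+w(f)$ and using Fatou's lemma gives statement 2 for $p=2$. By (2.2) and concentration for uniformly log-concave measures,
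$$\|\phi(f)-\nu^Y(\phi(f))\|_{L^p(\nu)}\le C\sqrt p\,\|f\|_{H^{-1}}.$$
Let $N\to\infty$ and use (2.3). ∎

By conditioning and translating, both statements apply to any Gibbs measure in $U$, around any point $z$ with $B(z,3)\Subset U$.

## 6. Exponential mixing

In this section we prove part (b) of the Theorem for $\nu=\nu_{D,h}$.

### 6.1 The Helffer–Sjöstrand formula

Fix a slice $Y$. For vector fields $V,V':E_N(D)\to E_N(D)$, define
$$\mathcal E(V,V')=\nu^Y\Big(\sum_{a,b}\partial_aV_b\,\partial_aV'_b+\operatorname{Hess}S(V,V')\Big),\qquad\mathcal E(V)=\mathcal E(V,V).$$
Here $a,b$ index the nodal coordinates, normalised to be orthonormal for $|\cdot|_N$.

For a cylinder function $F$ there is a vector field $U=U_F$ such that
$$\mathcal E(U,V)=\nu^Y(\partial_VF),\qquad\operatorname{Cov}_{\nu^Y}(F,G)=\nu^Y(\partial_UG),\qquad\sup|U|_N\le C_{D,F}.\tag{6.1}$$
This holds for all $V\in H^1_{\rm loc}$ with $\mathcal E(V)<\infty$ and all cylinder functions $G$. The constant is independent of $N$ and $Y$.

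We recall why. Let $\mathcal L=-\Delta+\nabla S\cdot\nabla$, and put $U=\nabla\int_0^\infty e^{-t\mathcal L}(F-\nu^YF)\,dt$. Integration by parts gives the covariance formula. Since $\operatorname{Hess}S\ge c_D|\cdot|_N^2$, the Bakry–Émery gradient estimate gives the uniform bound. The operator $\mathcal L$ is essentially self-adjoint on $C_c^\infty$, so Bochner's identity gives $\mathcal E(U)<\infty$. Differentiating the Poisson equation gives the first identity for compactly supported $V$, and a cutoff extends it to all $V$.

In particular, $\mathcal E(U_F)=\operatorname{Var}_{\nu^Y}F$. By Cauchy–Schwarz,
$$|\nu^Y(\partial_VG)|^2\le\mathcal E(V)\operatorname{Var}_{\nu^Y}G.\tag{6.2}$$

### 6.2 Coercivity

**Lemma 6.1.** There is $\lambda>0$, independent of $D$ and $h$, and there are events $\mathcal B_N$ with $\nu(\mathcal B_N)\to0$, such that on almost every slice, for all $V$ as above,
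$$\lambda\,\nu^Y\big(|V|_N^2\,1_{\mathcal B_N^c}\big)\le\mathcal E(V).$$

*Proof.* Tile the plane by unit squares $Q$ with integer vertices and centres $z_Q$. Call $Q$ *interior* if $B_Q=B(z_Q,3)\Subset D$. Let $|V|_{N,Q}^2=\delta^2\sum_{x\in Q}|V_x|^2$.

If $Q$ is not interior, then $B(z_Q,5)$ contains a unit disc outside $D$, on which $V$ vanishes. So
$$|V|_{N,Q}^2\le C\int_{B(z_Q,5)}|\nabla V|^2,\tag{6.3}$$
where $\nabla$ is the spatial gradient.

Let $Q$ be interior. Take $K$ from Corollary 5.2 with $\theta=3/4$, and let $T_Q$ be the event that all the $M_i(\phi)$ are $K$-thick on $Q$. On $T_Q$,
$$|\alpha_i\cdot\bar V_Q|\le2K\|\nabla V\|_Q+\Big(K\int_Q(\alpha_i\cdot V)^2dM_i\Big)^{1/2}.$$
The $\alpha_i$ span $\mathbb R^r$. So on $T_Q$ we have $|V|^2_{N,Q}\le C\,\mathcal H_Q(V)$, where $\mathcal H_Q$ is (2.2) with the integrals restricted to $Q$.

The Gibbs property gives $\nu(T_Q\mid\phi^{B_Q})\ge3/4$. Define
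$$\mathcal B_N=\bigcup_{Q\text{ interior}}\big\{\nu(T_Q\mid\mathcal T_N^{B_Q})<\tfrac12\big\}.$$
This is a finite union, so $\nu(\mathcal B_N)\to0$ by (2.3).

Let $\mathsf p$ be the conditional law given $\mathcal T_N^{B_Q}$. It lives on a translate of $E_N(B_Q)$. On that space $\operatorname{Hess}S\ge c|\cdot|_N^2$ with $c$ absolute, because $B_Q$ has radius 3. So $\mathsf p$ satisfies a Poincaré inequality with an absolute constant. If $\mathsf p(T_Q)\ge1/2$, then every scalar function $f$ satisfies
$$\mathsf p(f^2)\le5\operatorname{Var}_{\mathsf p}f+4\,\mathsf p(f^21_{T_Q})\le C\,\mathsf p\Big(\sum_a(\partial_af)^2\Big)+4\,\mathsf p(f^21_{T_Q}).$$
Apply this to each coordinate $V_b$ whose node lies in $Q$, and integrate:
$$\nu^Y\big(|V|_{N,Q}^21_{\mathcal B_N^c}\big)\le C\,\nu^Y\Big(\sum_{b\text{ in }Q}\sum_a(\partial_aV_b)^2+\mathcal H_Q(V)\Big).$$
Sum this inequality and (6.3) over all squares. The overlaps are bounded. ∎

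### 6.3 Decay

Let $F$ and $G$ be cylinder functions whose test functions are supported in open sets $O$ and $O'$ at distance $t>0$. Let $U=U_F$. For $m\in(0,1]$ to be chosen, put
$$\chi(x)=\exp\Big(m\min\big\{(\operatorname{dist}(x,O)-2\delta)_+,\ t-4\delta\big\}\Big)-1.$$
At each node whose hat function meets $O$, we have $\chi=0$. At each node whose hat function meets $O'$, we have $\chi=e^{m(t-4\delta)}-1$. So (6.1) gives
$$\mathcal E(U,[\chi^2U])=0,\qquad\nu^Y(\partial_{[\chi U]}G)=(e^{m(t-4\delta)}-1)\operatorname{Cov}_{\nu^Y}(F,G).\tag{6.4}$$

Let $H_{xy}$ be the $r\times r$ blocks of $\operatorname{Hess}S$ in the basis $(e_x)$. They vanish unless $x$ and $y$ share a triangle. They satisfy
$$\|H_{xy}\|\le C(1+\omega_N),\qquad\omega_N=\max_xW(\phi)(\operatorname{supp}e_x).$$
The measure $W(\phi)$ has no atoms and its total mass is integrable, so $\nu(\omega_N)\to0$. Since $U$ is bounded, $[\chi U]$ and $[\chi^2U]$ have finite energy, which justifies (6.4).

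In $\mathcal E([\chi U])-\mathcal E(U,[\chi^2U])$, the terms containing $\partial_a$ cancel exactly. By the symmetry of the Hessian,
$$\mathcal E([\chi U])=-\frac12\,\nu^Y\Big(\sum_{x,y}(\chi_x-\chi_y)^2\,U_x\cdot H_{xy}U_y\Big).$$
For nodes in a common triangle, $|\chi_x-\chi_y|\le Cm\delta\min(1+\chi_x,1+\chi_y)$. Therefore
$$\mathcal E([\chi U])\le C_1m^2\,\nu^Y\Big((1+\omega_N)\big(|[\chi U]|_N^2+|U|_N^2\big)\Big),$$
with $C_1$ independent of $D,h,F,G$.

Put $\epsilon_N=\nu^Y(\omega_N+1_{\mathcal B_N})$, so that $\nu(\epsilon_N)\to0$. Lemma 6.1 and the uniform bound in (6.1) give
$$\mathcal E([\chi U])\le\frac{C_1m^2}\lambda\big(\mathcal E([\chi U])+\mathcal E(U)\big)+C'\epsilon_N,$$
with $C'$ independent of $N$ and $Y$. Choose $m$ so that $C_1m^2/\lambda\le1/2$. Then
$$\mathcal E([\chi U])\le\operatorname{Var}_{\nu^Y}F+2C'\epsilon_N.$$

Insert this in (6.2) and (6.4), average over $Y$, and let $N\to\infty$ using (2.3). We obtain
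$$(e^{mt}-1)\,|\operatorname{Cov}_\nu(F,G)|\le\sqrt{\operatorname{Var}_\nu F\,\operatorname{Var}_\nu G}.$$
Since $\min\{1,(e^{mt}-1)^{-1}\}\le2e^{-mt}$, this is the mixing bound. It extends to all $F,G\in L^2$ by density.

Similarly, (6.1) and Lemma 6.1 give
$$\operatorname{Var}_{\nu^Y}F=\nu^Y(\partial_UF)\le\nu^Y\big(\|\delta F/\delta\phi\|^2_{L^2}\big)^{1/2}\big(\lambda^{-1}\operatorname{Var}_{\nu^Y}F+C'\epsilon_N\big)^{1/2}.$$
Averaging and letting $N\to\infty$ gives the Poincaré inequality. ∎

## 7. Independence of the boundary value

**Proposition 7.1.** Let $R_j\to\infty$, and let $h_j,h_j'$ be admissible on $B_{R_j}$. Then $\|\nu_{B_{R_j},h_j}-\nu_{B_{R_j},h'_j}\|_\rho\to0$ for every $\rho\ge1$.

*Proof.* Use the coupling of Lemma 4.1 in the interacting case, with $D=B_R$ and $R=R_j$. The integrand in the second term of (4.1) is now nonnegative.

*Step 1: $w$ is bounded on average.* Let $2\le a\le R-4$ and $\zeta=\zeta_a$. Taking $\chi=\zeta^2$ in (4.1) gives
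$$\mathbb E\int\zeta^4|\nabla w|^2\le C\,\mathbb E\int\zeta^2|w|^2+o(1).$$
For a Whitney square $Q$, let $\psi_Q$ be a fixed smooth probability density compactly supported in the open unit square, rescaled to $Q$. Then $|\bar w_Q|\le C\|\nabla w\|_Q+y_Q$, where $y_Q=|\int\psi_Qw|$.

Corollary 5.2(2), applied to $\phi$ and to $\phi'$, gives $\mathbb Ey_Q^2\le C\|\psi_Q\|_{L^2}^2\le C\ell_Q^{-2}$. Also $\sum_Q\ell_Q^2=\pi a^2$. So (3.1), with $\eta$ small and independent of $a$, gives
$$\limsup_N\mathbb E\int_{B_{a/2}}|w|^2\le Ca^2.\tag{7.1}$$

*Step 2: $w$ tends to zero locally.* Take a smooth $\chi$ that equals 1 on $B_{R^{1/2}}$, is supported in $B_{R^{3/4}}$, and satisfies $|\nabla\chi|\le C/(|x|\log R)$. Summing (7.1) over dyadic annuli bounds the right side of (4.1) by $C/\log R+o(1)$.

Now choose $N=N_j$ large. We obtain pairs $(\phi_j,\phi_j')$ whose marginals are within $1/j$ of the two measures in total variation. Their differences $w_j$ satisfy
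$$\mathbb E\int_{B_{\sqrt{R_j}}}|\nabla w_j|^2+\mathbb E\sum_i\int_{Q_0}\Psi(\alpha_i\cdot w_j)\,dM_i(\phi_j')\to0,\qquad\Psi(t)=t(e^t-1).$$

For every $\varepsilon>0$ we have $|t|\le\varepsilon+C_\varepsilon\Psi(t)$. So if all the $M_i(\phi_j')$ are $K$-thick on $Q_0$, then
$$|\alpha_i\cdot(\bar w_j)_{Q_0}|\le2K\|\nabla w_j\|_{Q_0}+\varepsilon+C_\varepsilon K\int_{Q_0}\Psi(\alpha_i\cdot w_j)\,dM_i(\phi_j').$$
By Corollary 5.2(1), $(\bar w_j)_{Q_0}\to0$ in probability. With $B=B_{\rho+1}$, it follows that $\|w_j\|_{H^1(B)}\to0$ in probability.

*Step 3: cutting along $\partial B$.* Put $\zeta=\zeta_{\rho+1}$. Let $w$ be Lipschitz on $\bar B$, write $\|w\|=\|w\|_{H^1(B)}$, and let $g$ be the harmonic extension of $w|_{\partial B}$. Then $h_B(\phi+w)=h_B(\phi)+g$.

Let $\hat g_k$ be the Fourier coefficients of $w|_{\partial B}$. The Dirichlet-to-Neumann energy is a multiple of $\sum|k||\hat g_k|^2$, and the trace inequality gives $|\hat g_0|^2+\sum|k||\hat g_k|^2\le C\|w\|^2$. By Cauchy–Schwarz, $|g|^2\le C\|w\|^2\log(e/\zeta)$ on $B$. Hence
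$$e^{2|g|}\le Ce^{C\|w\|^2}\zeta^{-\beta},\qquad\text{and}\qquad e^{2|g|}-1\le C\|w\|\,\zeta^{-\beta}\ \text{ if }\|w\|\le1.\tag{7.2}$$

Let $\tilde X$ be an independent copy of $X_B$, and put
$$J(\phi)=\int_B\zeta^{-\beta}\,dW\big(h_B(\phi)+\tilde X\big).$$
We claim that $J(\phi)$ is tight, uniformly over $\phi\sim\nu_{B_{\rho+3},h}$. Use the coupling $\phi=\phi'+w$ of Proposition 5.1. By (7.2),
$$J(\phi)\le Ce^{C\|w\|^2}\int_B\zeta^{-2\beta}\,dW\big(h_B(\phi')+\tilde X\big).$$
The law of $h_B(\phi')+\tilde X$ is at most three times that of $X_{B_{\rho+3}}|_B$. So the claim follows from Lemma 3.1 and Proposition 5.1. By the Gibbs property, the variables $J_j=J(\phi_j')$ are tight as well.

*Step 4: total variation.* Let $k_j=h_B(\phi_j')$, so that $h_B(\phi_j)=k_j+g_j$, with $g_j$ the harmonic extension of $w_j|_{\partial B}$. By the Gibbs property, it suffices to show that $\|\nu_{B,k_j+g_j}-\nu_{B,k_j}\|_\rho\to0$ in probability.

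Let $\tilde{\mathbb E}$ denote expectation over $\tilde X$, and put
$$\Lambda_k(F)=\tilde{\mathbb E}\big[F(k+\tilde X)\,e^{-W(k+\tilde X)(B)}\big].$$
Fix $\vartheta\in C_c^\infty(B;[0,1])$ equal to 1 on $B_\rho$. Let $\mathcal R_j$ be the Cameron–Martin density of the shift by $\vartheta g_j$. If $|F|\le1$ and $F$ depends only on the field in $B_\rho$, then
$$\Lambda_{k_j+g_j}(F)=\tilde{\mathbb E}\big[\mathcal R_j\,F(k_j+\tilde X)\,e^{-W(k_j+\tilde X+(1-\vartheta)g_j)(B)}\big].$$
By (2.1) and (7.2), when $\|w_j\|\le1$,
$$\sup_F|\Lambda_{k_j+g_j}(F)-\Lambda_{k_j}(F)|\le\tilde{\mathbb E}|\mathcal R_j-1|+\tilde{\mathbb E}\min\{1,C\|w_j\|J_j\}.$$
The right side tends to zero in probability, because $\|\vartheta g_j\|_\nabla\le C\|w_j\|\to0$ and the $J_j$ are tight. Moreover $\Lambda_{k_j}(1)\ge\tilde{\mathbb E}e^{-J_j}$, so $1/\Lambda_{k_j}(1)$ is tight. Normalising completes the proof. ∎

## 8. Proof of the Theorem

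**(a)** If $U\Supset B_R$, the restriction to $B_R$ of any Gibbs measure in $U$ is a mixture of measures $\nu_{B_R,h}$. By Proposition 7.1, the $\|\cdot\|_\rho$-diameter of the set of all such mixtures tends to zero as $R\to\infty$.

So the measures $\nu_{B_R,h}$ converge on each $B_\rho$, uniformly in $h$. The limits are consistent and define a law $\nu_\infty$ on $\mathcal D'$. Every Gibbs measure on the plane equals $\nu_\infty$.

The Gibbs property for a disc $B$ can be tested with bounded measurable functions of the field in bounded regions. It therefore passes to local total variation limits, and $\nu_\infty$ is Gibbs.

Corollary 5.2(2) and a partition of unity give
$$\|\phi(f)\|_{L^p(\nu_\infty)}\le C\sqrt p\sum_{z\in\mathbb Z^2}\|f\|_{L^2(B(z,1))}.\tag{8.1}$$
The sum is bounded by a Schwartz norm of $f$. By Minlos' theorem, $\nu_\infty$ is carried by $\mathcal S'$.

**(b)** For cylinder functions, the bounds of Section 6 pass to the limit. The mixing bound then extends by density.

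**(c)** *Axioms.* By (8.1) and Hölder's inequality, the $k$-th moment of the field is bounded by $(C\sqrt k)^k$ times a product of fixed Schwartz norms. This is the growth condition E0″ of [OS]. Symmetry of the moments is automatic, and clustering follows from (b).

A Euclidean motion maps $\nu_{B_R,0}$ to $\nu_{B(z,R),0}$ for some $z$. Both converge to $\nu_\infty$ by the argument in (a). So $\nu_\infty$ is Euclidean invariant.

For reflection positivity, cut $B_R$ along a diameter. Then $X_{B_R}$ is the sum of independent Dirichlet fields in the two halves and an independent reflection-symmetric field. The diameter has no $W$-mass, and $W$ is local. So under $\nu_{B_R,0}$, given the symmetric part, the field in one half and the reflection of the field in the other half are independent and identically distributed. This gives reflection positivity, which passes to the limit.

*Gap.* Let $F\in L^2(\nu_\infty)$ be real and centred, and depend on the field at positive times. Let $\hat F$ be its vector in the Osterwalder–Schrader Hilbert space. By (b),
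$$\langle\hat F,e^{-tH}\hat F\rangle\le2e^{-mt}\operatorname{Var}F .$$
Such vectors span a dense subspace of the orthogonal complement of the vacuum. So $H\ge m$ on that complement.

*The mass is finite.* Suppose the complement were zero. By Euclidean invariance, the covariance of the first component $\phi^1$ would be a translation-invariant distribution supported on the diagonal. For $f\in C_c^\infty(B_1)$, the function $p\mapsto\operatorname{Var}\phi^1(fe^{ip\cdot x})$ would then be a polynomial. By Corollary 5.2(2) it tends to zero at infinity, so it vanishes. Then $\phi^1(f)$ is deterministic, which contradicts the Gibbs property.

*Non-Gaussianity.* Take $f=\psi\alpha_1$, with $0\le\psi\in C_c^\infty(B_3)$ equal to 1 on $Q_0$. Write $\phi=tf+\phi^\perp$, where $t=\langle\phi,f\rangle_\nabla/\|f\|_\nabla^2$. By the Gibbs property, the conditional density of $t$ given $\phi^\perp$ is proportional to
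$$\exp\Big(-\tfrac12t^2\|f\|_\nabla^2-\sum_i\mu_i\int_{B_3}e^{t\alpha_i\cdot f}dM_i(\phi^\perp)\Big).$$
Since $M_1(\phi^\perp)(Q_0)>0$ almost surely, this decays doubly exponentially as $t\to+\infty$. For a Gaussian field the conditional law would be Gaussian.

**(d)** Let $s>0$ and $u\in\mathbb R^r$. By the definition of $M_i$, if $\phi\sim\nu_{B_R,0}$ with couplings $\mu$, then $\phi(s\,\cdot)+u\sim\nu_{B_{R/s},u}$ with couplings
$$\mu_i'=\mu_i\,s^{2+\gamma_i^2/2}e^{-\alpha_i\cdot u}.$$
By (a), the constant boundary value does not affect the limit. So $m_{\rm phys}(\mu')=s\,m_{\rm phys}(\mu)$.

If $n=r+1$, the equations $\log\mu_i=(2+\gamma_i^2/2)\log s-\alpha_i\cdot u$ have a unique solution $(s,u)$. It satisfies
$$\log s=\frac{\sum_in_i\log\mu_i}{\sum_in_i(2+\gamma_i^2/2)}.$$
This proves (d), with $C(\alpha)=m_{\rm phys}(1,\dots,1)$. ∎

**Remark.** The convex hull condition is necessary for (a). If it fails, some $e\ne0$ has $\alpha_i\cdot e\le0$ for all $i$. For $t\ge0$, the density of $\nu_{D,te}$ with respect to the law of $te+X_D$ is then bounded uniformly in $t$. So the field follows its boundary value to infinity.
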